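\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{wlc}{Weak Lang conjecture}
\newtheorem*{fpt}{Fibered power theorem}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}
\begin{center}{\bf Lang's conjecture, sumsets, and uniformity beyond general type}\\
Claude. Autonomous unpublished manuscript
\end{center}

We show that the weak Lang conjecture bounds rational points uniformly in
{\em every} family of varieties, with no assumption on the fibers. The bound
is $C\,|A+\cdots+A|^a$, where $A$ is any finite set containing the coordinates
of the points, and the exponent $a$ is determined by canonical classes. The
case $a=0$ contains Abramovich's uniformity theorem. Positive values of $a$
give uniform bounds of Batyrev--Manin type, the conjectured upper bound on the
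growth exponent for all Fano varieties, and Rudin's exponent $1/2$ for squares
in arithmetic progressions.

\section{Introduction}

Caporaso, Harris and Mazur \cite{chm} deduced from Lang's conjecture that
curves of genus $g>1$ over a given number field have boundedly many rational
points. Abramovich \cite{abr} extended this to families of {\em geometrically
mordellic} (GeM) varieties, those all of whose subvarieties are of general
type.

Other varieties may have infinitely many points, and then one asks how fast
their number grows. Batyrev and Manin \cite{bm} predict the exponent from the
canonical class. We will see that uniform boundedness is the first member of a
scale of uniform estimates with exponents of this kind, and that the whole
scale follows from the same conjecture of Lang.

\subsection{Lang's conjecture}
Throughout, $K$ is a finitely generated field over $\BQ$. Schemes are of finite
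type over a field of characteristic $0$, and varieties are geometrically
integral. A point is regarded as a variety of general type.

\begin{wlc} If $W$ is a positive dimensional variety of general type over a
finitely generated field $K'\supset\BQ$, then $W(K')$ is not Zariski dense.
\end{wlc}

We need this only for finite extensions $K'$ of $K$. A proof has recently been
announced in \cite{oai}, Theorem C. We have not checked that proof and keep the
conjecture as a hypothesis. Granting \cite{oai}, all our results are
unconditional.

\subsection{Fibered powers and exceptional subvarieties}
The second hypothesis of \cite{abr} was Conjecture H. It was proved for curves
in \cite{chm}, for surfaces in \cite{has}, and in general in \cite{fib}. We use
the following form.

\begin{fpt} Let $\cY\to S$ be a dominant morphism of varieties whose geometric
generic fiber is a positive dimensional variety of general type. For some $n$,
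the main component of $\cY^n_S$ admits, over a finite extension of the ground
field, a dominant rational map to a positive dimensional variety of general
type.
\end{fpt}

Thus weak Lang alone is known to bound the points on the fibers of a GeM
family, uniformly over extensions of bounded degree. See \cite{abr},
\cite{av}, and for curves \cite{pac}. To go further we make two definitions.

\medskip\noindent
{\bf Definition.} 1. Let $Y$ be a variety over an algebraically closed field,
with a morphism $\phi:Y\to\BA^N$. A {\em model} of $Y$ is a smooth projective
variety $\tilde Y$ birational to $Y$, on which $\phi$ extends to a morphism to
$\BP^N$, such that the pullback $P$ of the hyperplane at infinity has simple
normal crossing support. Put $\Delta=P_{\rm red}$ and
$$D_0(\tilde Y)=K_{\tilde Y},\qquad
D_a(\tilde Y)=K_{\tilde Y}+\Delta+aP\quad(a>0).$$
We say that $Y$ is {\bf of $a$-general type} if $D_a(\tilde Y)$ is big or $Y$
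is a point. Otherwise $Y$ is {\bf $a$-exceptional}.

2. Let $X\to B$ and $\phi:X\to\BA^N$ be morphisms of $K$-schemes. An
{\em $a$-exceptional family} consists of a morphism $S\to B$ and a closed
subscheme of $X\times_BS$ all of whose geometric fibers over $S$ are
$a$-exceptional varieties. An {\bf $a$-exceptional set} is the union of the
images in $X$ of finitely many such families.
\medskip

For a generically finite surjection of models $\rho:\tilde Y'\to\tilde Y$
compatible with $\phi$, the ramification formula and its logarithmic version
give
\begin{equation}\label{ram}
D_a(\tilde Y')\geq\rho^*D_a(\tilde Y).
\end{equation}
If $\rho$ is birational, the difference is contracted by $\rho$. So the first
definition does not depend on the model. If $\phi$ is generically finite and
$a>0$, a positive dimensional $Y$ is $a$-exceptional exactly when its
logarithmic Fujita invariant $\inf\{t: K_{\tilde Y}+\Delta+tP\mbox{ is big}\}$
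is at least $a$.

\subsection{Summary of results}
Write $hA=A+\cdots+A$ for the $h$-fold sumset of a finite set $A$.

\begin{thm}\label{main} Assume the weak Lang conjecture. Let $X\to B$ and
$\phi:X\to\BA^N$ be any morphisms of $K$-schemes. Fix a real number $a\geq0$
and an integer $d\geq1$. There are integers $C,h\geq 1$ and an $a$-exceptional
set $E\subset X$ such that
$$\#\{x\in X_b(L)\setminus E:\ \phi(x)\in A^N\}\ \leq\ C\,|hA|^a$$
for every extension $L/K$ of degree at most $d$, every $b\in B(L)$, and every
nonempty finite set $A\subset L$.
\end{thm}

For a GeM family take $a=0$ and $\phi=0$. Then $E$ is empty, and we recover
Theorems 1 and 3 of \cite{abr}. For each $a>0$ the exponent cannot be lowered
(\S\ref{sharp}). No heights appear: the elements of $A$ and the coefficients of
$X_b$ may be arbitrarily large.

The set $E$ can be controlled without the geometric Lang conjecture.

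\begin{thm}\label{open} In theorem \ref{main}, suppose that $X\to B$ is a
dominant morphism of integral schemes, and that every component of its
geometric generic fiber is of $a$-general type. Then $E$ is not Zariski dense
in $X$.
\end{thm}

For a positive dimensional projective variety $Y$ with an ample line bundle
$M$, let $\alpha(Y,M)=\inf\{t:K_{\tilde Y}+tM\mbox{ is big}\}$ be the Fujita
invariant, computed on a resolution. Heights are multiplicative and relative to
the ground field.

\begin{thm}\label{height} Assume the weak Lang conjecture. Let $X\to B$ be a
morphism of projective schemes over a number field $K$. Let $M$ be a semiample
line bundle on $X$ which is ample on the fibers, and let $a>1$.
\begin{enumerate}
\item There is $C$ such that for all $b\in B(K)$ and $T\geq1$, at most $CT^a$
points $x\in X_b(K)$ with $H_M(x)\leq T$ lie on no positive dimensional
geometric subvariety $Y\subset X_b$ with $\alpha(Y,M)\geq a$.
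\item If $B=\operatorname{Spec}K$ and $X$ is a variety with $\alpha(X,M)<a$,
then some dense open subset of $X$ has $O(T^a)$ rational points with
$H_M\leq T$.
\end{enumerate}
\end{thm}

For instance, a smooth cubic surface has $O(T^{1+\epsilon})$ points off its
lines, with a constant independent of the surface. For comparison, the
determinant method \cite{hb}, \cite{sal} gives unconditional uniform bounds,
with exponents which in general exceed the Fujita invariant. McKinnon
\cite{mck} derived the Batyrev--Manin bound for a fixed variety of nonnegative
Kodaira dimension from Vojta's height inequality, a stronger hypothesis than
ours.

To prove theorem \ref{main} we apply at most $an$ linear forms to the
coordinates of $n$ points of $X_b$. For large $n$ the resulting map has general
fibers of general type, so it is generically bounded-to-one on rational points.
It takes at most $|hA|^{an}$ values, and we extract an $n$-th root. Counting
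arguments in which linear relations produce curves of genus $>1$ go back to
Bombieri, Granville and Pintz \cite{bgp}. Such arguments were combined with
\cite{chm} in \cite{cg} and \cite{ss}. The sharp exponent comes from letting
the dimension of the fibers grow.

\section{Proof of theorem \ref{main}}

\subsection{Preliminaries}
A point of an integral $K$-scheme with values in an extension field is called
{\em generic} if it lies over the generic point.

\begin{lem}\label{cover} Let $f:Z\to V$ be a dominant morphism of integral
$K$-schemes, and let $\phi:Z\to\BA^N$. Suppose that every component of the
geometric generic fiber of $f$ is of $a$-general type. Let $\Omega\supset K$ be
algebraically closed and let $z\in Z(\Omega)$ be generic. Then every subvariety
$Y\subset f^{-1}(f(z))$ containing $z$ is of $a$-general type.
\end{lem}

{\bf Proof.} Let $F\subset\Omega$ be the algebraic closure of the residue field
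of $f(z)$. The point $z$ is generic over $F$ in one component $W$ of the fiber
and lies on no other, so $Y\subset W_\Omega$. Spread $Y$ out to a family
$\cY\subset S\times W$ over an $F$-variety $S$. Since $z\in Y$, this family
dominates $W$. Cut $S$ by generic hyperplanes, enlarging $F$ to contain their
coefficients, until $\cY\to W$ is dominant and generically finite. Up to field
extension, this does not change the generic member.

Choose a model $\tilde\cY$ which maps to a model of $W$ and to a
compactification of $S$. By (\ref{ram}), $D_a(\tilde\cY)$ is big. Its
restriction to the geometric generic fiber $\tilde Y$ over $S$ is therefore
big, and by adjunction this restriction is $D_a(\tilde Y)$. \qed

\begin{lem}\label{const} Let $X\to B$ have geometrically integral fibers, with
$B$ integral, and let $\phi:X\to\BA^N$. Over some dense open subset of $B$,
either all geometric fibers are of $a$-general type or none is.
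\end{lem}

{\bf Proof.} We use \cite{hmx}, Theorem 1.8(3): in a smooth projective family
with a relative simple normal crossing $\BQ$-divisor $\Gamma$ having
coefficients in $[0,1]$, the volume of the log canonical divisor of the fibers
is constant. Spread out a model of the generic fiber, using a finite \'etale
base change if necessary. For $a=0$ take $\Gamma=0$.

For $a>0$, fix an integer $q>a$ and pullbacks $H_1,\ldots,H_q$ of general
hyperplanes of $\BP^N$. Shrink the base so that $\Delta+\sum H_j$ has relative
simple normal crossings. Taking $\Gamma=\Delta+(t/q)\sum H_j$, we see that for
each rational $t\in(0,a)$ the bigness of $D_t$ is independent of the fiber.
Finally, $D_a$ is big if and only if $D_t$ is big for some such $t$. \qed

\subsection{Fibers of general type}
The next statement is a variant of Theorems 1 and 3 of \cite{abr}. The GeM
hypothesis is replaced by passage to an open set, and an ultraproduct does the
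work of the prolongable points used there. This is our only use of Lang's
conjecture.

\begin{prp}\label{gen} Assume the weak Lang conjecture. Let $f:Z\to V$ be a
dominant morphism of integral $K$-schemes, such that every component of the
geometric generic fiber is of general type. Given $d$, there are a dense open
$U\subset Z$ and an integer $C$ such that $f:U(L)\to V(L)$ is at most
$C$-to-one whenever $[L:K]\leq d$.
\end{prp}

{\bf Proof.} We may assume that $V$ and $Z\subset\BA^r$ are affine. Since $K$
is countable, there is a decreasing sequence of dense open sets $U_i\subset Z$
such that every dense open set contains one of them. If the proposition fails,
we find extensions $L_i$ of degree at most $d$ and finite sets
$\Sigma_i\subset U_i(L_i)$, each inside one fiber, with $|\Sigma_i|\to\infty$.
Passing to a subsequence, we may assume that all $L_i$ have the same degree $e$.

Using a basis of $L_i$, regard $\Sigma_i$ as a subset of $K^{re}$. The $e$
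conjugates of a point are given by $e$ linear maps $\BA^{re}\to\BA^r$ over
$\overline K$. Together these form an isomorphism $\BA^{re}\to(\BA^r)^e$.

Fix a nonprincipal ultrafilter on the indices, and let $K^*\subset\Omega$ be
the ultrapowers of $K\subset\overline K$. The ultraproduct of the $\Sigma_i$ is
an infinite set $\Sigma\subset(K^*)^{re}$. We also obtain a linear isomorphism
$(z_1,\ldots,z_e):\BA^{re}_\Omega\to(\BA^r_\Omega)^e$ and points
$v_1,\ldots,v_e\in V(\Omega)$ such that
\begin{equation}\label{generic}
z_j(y)\mbox{ is a generic point of }Z\mbox{ and }f(z_j(y))=v_j,
\qquad\mbox{for all }y\in\Sigma.
\end{equation}

Let $Y$ be a positive dimensional component of the Zariski closure of $\Sigma$
in $\BA^{re}_{K^*}$. The rational points $\Sigma\cap Y$ are dense in $Y$, so
$Y$ is geometrically integral and they are dense in $Y_\Omega$. It follows
that:

\smallskip
$(*)$ {\em If $F\subset\Omega$ is a countable field of definition of
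$Y_\Omega$, some point of $\Sigma\cap Y$ is generic in $Y$ over $F$.}
\smallskip

\noindent Indeed, genericity amounts to countably many inequations. Any
finitely many can be satisfied in $\Sigma\cap Y$, and ultraproducts are
countably saturated.

We claim that $Y$ is of general type. Take a countable algebraically closed
$F\supset K$ over which $Y$ and all the $z_j$ and $v_j$ are defined, and take
$y$ as in $(*)$. Let $Y_j$ be the closure of the image of $Y$ under
$(z_1,\ldots,z_j)$, so that $Y_0$ is a point and $Y_e\cong Y$. Consider the
locus of $z_j(y)$ over the algebraic closure of $F(z_1(y),\ldots,z_{j-1}(y))$.
It is a component of the geometric generic fiber of $Y_j\to Y_{j-1}$. It is
also a subvariety of $f^{-1}(v_j)$ through $z_j(y)$, so it is of general type
by (\ref{generic}) and lemma \ref{cover}. By Viehweg \cite{vie}, Satz III, a
fiber space whose base and general fiber are of general type is of general
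type. Applying this to the Stein factorizations of the maps $Y_j\to Y_{j-1}$
proves the claim.

Now $Y$ is defined over a subfield of $K^*$ finitely generated over $K$. As $K$
is algebraically closed in $K^*$, this subfield is $K(S)$ for a $K$-variety
$S$. Spread $Y$ out to $\cY\to S$, and take $n$ as in the fibered power
theorem. By $(*)$, choose $y_1,\ldots,y_n\in\Sigma\cap Y$ with $y_j$ generic
over $K(S)(y_1,\ldots,y_{j-1})$. Then $K(S)(y_1,\ldots,y_n)\subset K^*$ is the
function field of the main component of $\cY^n_S$. Every dense affine open
subset of this component thus has a $K^*$-point, and hence a $K$-point. So its
$K$-points are dense. Over a finite extension of $K$ it dominates a positive
dimensional variety of general type, contrary to the weak Lang conjecture. \qed

\subsection{Linear sections of powers}
The main geometric point is that the pole order of an $n$-tuple of affine
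vectors is the maximum of the individual pole orders, not their sum. The
boundary $\Delta$ therefore costs one hyperplane in all, however large $n$ is.

\begin{lem}\label{sect} Let $Y$ be of $a$-general type with respect to
$\phi:Y\to\BA^N$. There are integers $n\geq1$ and $0\leq m\leq an$, and an
$m\times nN$ matrix $R$ of nonnegative integers, with the following property.
Let $\Phi=\phi\times\cdots\times\phi:Y^n\to\BA^{nN}$. Then
$R\circ\Phi:Y^n\to\BA^m$ is dominant, and every component of its geometric
generic fiber is of general type.
\end{lem}

{\bf Proof.} If $a=0$ or $Y$ is a point, take $n=1$ and $m=0$. Otherwise choose
a rational $t\in(0,a)$ with $K_{\tilde Y}+\Delta+tP$ big. Choose $n$ with
$n(a-t)\geq2$, and put $m_0=\lceil nt+1\rceil\leq an$.

Let $Z$ be a model of $(Y^n,\Phi)$ with a birational morphism
$(p_1,\ldots,p_n):Z\to\tilde Y^n$. Let $H$ be the pullback to $Z$ of the
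hyperplane at infinity of $\BP^{nN}$. The multiplicity of $H$ along a prime
divisor is the largest pole order of a coordinate of $\Phi$, or $0$ if there is
no pole. Hence $H=\max_jp_j^*P$, and
$$\sum_jp_j^*P\leq nH,\qquad
\Big(\sum_jp_j^*\Delta\Big)_{\rm red}=H_{\rm red}\leq H.$$
By the logarithmic ramification formula for $Z\to\tilde Y^n$,
$$K_Z+m_0H\ \geq\ K_Z+H_{\rm red}+t\sum_jp_j^*P\ \geq\
\sum_jp_j^*(K_{\tilde Y}+\Delta+tP).$$
So $K_Z+m_0H$ is big.

Let $r=\dim\Phi(Y^n)$ and $m=\min(m_0,r)$. For a general $m\times nN$ matrix
$R$, the map $R\circ\Phi$ is dominant. The equations $R\circ\Phi=c$, with
$c\in\BA^m$, define $m$ members of the base point free system on $Z$ given by
the hyperplanes of $\BP^{nN}$. By Bertini's theorem they meet transversally for
$(R,c)$ in a dense open set. Matrices of nonnegative integers are Zariski
dense, so we may fix such an $R$ for which both statements hold with $c$
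generic.

A component of the geometric generic fiber is then birational to a component
$G$ of this smooth intersection, and $K_G=(K_Z+mH)|_G$. If $m<m_0$ then $m=r$,
so $\Phi$ is constant on $G$ and $H|_G$ is trivial. In either case
$K_G=(K_Z+m_0H)|_G$. This is big, since $G$ contains a generic point of $Z$.
\qed

\subsection{Proof of theorem.}
We use induction on the largest dimension $s$ of a fiber, for all families and
all $d$ at once. Since $|hA|$ is at least $1$ and nondecreasing in $h$, a
finite sum of bounds of the required form is again bounded by one of that form.
If the fibers are finite their cardinalities are bounded, and we take
$E=\emptyset$.

Let $s>0$. By Noetherian induction we may take $B$ integral, and it is enough
to treat some dense open subset of $B$. After shrinking $B$ there is a finite
surjection $B'\to B$, with $B'$ integral, such that $X\times_BB'$ is covered by
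finitely many closed subschemes, each flat over $B'$ with geometrically
integral fibers. A point of $B(L)$ lifts to $B'$ over an extension of bounded
degree. Exceptional families for these subschemes are exceptional families for
$X\to B$. Increasing $d$, we may therefore assume that $X\to B$ is flat with
geometrically integral fibers of dimension $s$.

Shrink $B$ as in lemma \ref{const}. If all the fibers are $a$-exceptional, take
$E=X$. Otherwise apply lemma \ref{sect} to the geometric generic fiber. It
gives $n,m,R$ such that proposition \ref{gen} applies to the morphism of
integral schemes
$$f:X^n_B\to B\times\BA^m,\qquad
(x_1,\ldots,x_n)\mapsto\big(b,\,R(\phi(x_1),\ldots,\phi(x_n))\big).$$
We obtain a dense open set $U_n\subset X^n_B$ and an integer $C_0$ such that
$f$ is at most $C_0$-to-one on $U_n(L)$ whenever $[L:K]\leq d$.

To produce many points of $U_n$ we descend the tower of fibered powers, as in
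\cite{chm}, Lemma 1.1. For $j=n-1,\ldots,0$ let $U_j\subset X^j_B$ be the image
of $U_{j+1}$ under the map forgetting the last point. By flatness it is open
and dense. Replace $B$ by $U_0$. For $0\leq j<n$ consider the family
$$X^{(j)}=(U_j\times_BX)\setminus U_{j+1}\ \longrightarrow\ U_j,$$
with its reduced structure and with $\phi$ taken on the last factor. Its fibers
are proper closed subsets of fibers of $X\to B$, so they have dimension less
than $s$. The inductive hypothesis gives $a$-exceptional sets
$E^{(j)}\subset X^{(j)}$ and constants $C_1,h_1$ valid for all $j$. Let
$E\subset X$ be the union of the images of the $E^{(j)}$. This is an
$a$-exceptional set.

Fix $L,b,A$. Let $\Sigma$ be the set to be counted, and put $\mu=C_1|h_1A|^a$.
For any $u\in U_j(L)$ over $b$, at most $\mu$ points $x\in\Sigma$ have
$(u,x)\notin U_{j+1}$. We may suppose that $|\Sigma|\geq\mu$. Choosing points
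one at a time, we find
$$|\Sigma^n\cap U_n(L)|\geq(|\Sigma|-\mu)^n.$$
Choose $h\geq h_1$ at least as large as every row sum of $R$. On $\Sigma^n$,
each of the last $m$ coordinates of $f$ takes at most $|hA|$ values. Hence
$$(|\Sigma|-\mu)^n\leq C_0|hA|^m\leq C_0|hA|^{an},$$
and $|\Sigma|\leq(C_1+C_0^{1/n})\,|hA|^a$. \qed

\section{Refinements and applications}

\subsection{Proof of theorem \ref{open}}
By lemma \ref{cover}, no $a$-exceptional subvariety of a fiber passes through a
generic point of $X$. So the constructible set $E$ misses the generic point,
and is not dense. \qed

\subsection{Sharpness}\label{sharp}
The hypothesis of theorem \ref{main} is necessary. Apply its conclusion with
$a=0$ and $\phi=0$ to a single variety of general type. By the argument just
given, the rational points are finite in number outside a proper closed subset.
Thus theorem \ref{main}, for all $K$, is equivalent to the weak Lang
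conjecture.

The exponent is best possible. Given $0\leq a'<a$, choose positive integers
$N,q$ with $a'<N/q<a$. Take $X=\BA^N$ over a point, and
$\phi=(x_1^q,\ldots,x_N^q)$. On a model of a subvariety $Y$ of dimension $s>0$
we have $P=qP_1$, where the polar divisor $P_1$ of $(x_1,\ldots,x_N)$ is big.
Some form $dx_{i_1}\wedge\cdots\wedge dx_{i_s}$ is a nonzero section of
$K_{\tilde Y}+\Delta+sP_1$. Since $aq>s$, it follows that $D_a(\tilde Y)$ is
big. So $E$ is empty. For $A=\{1,\ldots,T^q\}$ there are at least $T^N$ points,
whereas $|hA|^{a'}=O(T^{qa'})$ for each fixed $h$.

Finally, $h$ must grow as $a$ tends to $0$. The hyperbola $xy=1$ in $\BA^2$ is
of $a$-general type for all $a>0$. If $A=A^{-1}$, it has $|A|$ points in $A^2$.
Since $|hA|\leq|A|^h$, we need $h\geq1/a$.

\subsection{Progressions and integral points}
Let $A$ be an arithmetic progression of length $n$. Then $|hA|\leq hn$,
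whatever its first term and difference. More generally, if
$|A+A|\leq\kappa|A|$ then $|hA|\leq\kappa^h|A|$ by Pl\"unnecke's inequality.

\begin{cor} Assume the weak Lang conjecture. Let $L$ be a number field of
degree at most $d$ and let $g\in L[t]$ have degree $e\geq1$. An arithmetic
progression of length $n$ in $L$ contains
$O_{d,e,\epsilon}(n^{1/e+\epsilon})$ elements of $g(L)$.
\end{cor}

{\bf Proof.} Let $B$ parametrize polynomials of degree $e$, let
$X=B\times\BA^1$, and let $\phi(g,t)=g(t)$. On each fiber $D_a$ has degree
$ae-1$, so $E$ is empty for $a>1/e$. \qed
\medskip

For squares, Rudin \cite{rud} conjectured $O(n^{1/2})$. The unconditional bound
of Bombieri and Zannier \cite{bz} is $O(n^{3/5+\epsilon})$.

\begin{cor} Assume the weak Lang conjecture. Fix $N,D,d$ and $a>0$. There is
$C$ with the following property. Let $L$ be a number field of degree $d$, let
$X\subset\BA^N_L$ be defined by equations of degree at most $D$, and let
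$T\geq1$. Among the points of $X$ in $\mathcal{O}_L^N$ whose coordinates have
all conjugates of absolute value at most $T$, at most $CT^{ad}$ lie on no
$a$-exceptional subvariety of $X$.
\end{cor}

{\bf Proof.} Apply theorem \ref{main} over $\BQ$ to the universal family, with
$\phi$ given by the coordinates. Let $A_T$ be the set of integers of $L$ with
all conjugates bounded by $T$. Two distinct integers differ by at least $1$ in
some embedding. Comparing volumes in $L\otimes\mathbb{R}$ gives
$|hA_T|\leq|A_{hT}|\leq(2hT+1)^d$. \qed

\begin{cor} Assume the weak Lang conjecture. Let $F$ be a nonsingular integral
form of degree $n$ in $n\geq2$ variables, and let $\epsilon>0$. There is a
nonzero polynomial $G$ such that, uniformly in $c$, the equation $F(x)=c$ has
$O(T^\epsilon)$ integer solutions with $|x_i|\leq T$ and $G(x)\neq0$.
\end{cor}

{\bf Proof.} Apply theorem \ref{open} to $F:\BA^n\to\BA^1$, with $\phi$ the
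identity. The closure in $\BP^n$ of the generic fiber is smooth with smooth
boundary, and its log canonical divisor is trivial. So it is of
$\epsilon$-general type. \qed
\medskip

Since $G$ has $O(T^{n-1})$ integer zeros in the box, $F$ takes
$\gg T^{n-\epsilon}$ values on $\{1,\ldots,T\}^n$. For example,
$\gg Q^{1-\epsilon}$ integers up to $Q$ are sums of three positive cubes.

\subsection{Proof of theorem \ref{height}}
Choose $q\geq1$ such that $M^{\otimes q}$ is generated by sections
$s_1,\ldots,s_N$. Let $V\to X$ be the complement of the zero section in the
total space of $M^{-1}$. The $s_j$ define a morphism $\phi:V\to\BA^N$,
homogeneous of degree $q$. It is quasi-finite on each $V_b$, because $M$ is
ample on $X_b$.

\begin{lem}\label{cone} Let $a>1$, let $Y'$ be a geometric subvariety of $V_b$,
and let $Y$ be the closure of its image in $X_b$. If $Y$ is a point or
$\alpha(Y,M)<a$, then $Y'$ is of $(a/q)$-general type.
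\end{lem}

{\bf Proof.} We may assume $\dim Y'>0$. Let $\tilde Y$ be a resolution of $Y$.
We omit pullbacks from the notation.

Suppose that $\dim Y'=\dim Y$, and take a model $\tilde Y'$ mapping to
$\tilde Y$. The coordinates of $\phi$ are sections of $\mathcal{O}(P)$ with the
same ratios as the generating sections $s_j$. Hence $P-qM$ is linearly
equivalent to an effective divisor. So $D_{a/q}(\tilde Y')$ is the sum of the
big class $K_{\tilde Y}+aM$ and an effective class.

Otherwise $Y'$ is the full inverse image of $Y$. As a model take the
$\BP^1$-bundle over $\tilde Y$ compactifying $M^{-1}$, with sections $S_0$ and
$S_\infty$. Then
$$P=qS_\infty,\qquad\Delta=S_\infty,\qquad S_\infty\sim S_0+M,\qquad
K_{\tilde Y'}\sim K_{\tilde Y}-S_0-S_\infty.$$
Choose $t\in(1,a)$, with $t>\alpha(Y,M)$ if $\dim Y>0$. We have
$$D_{a/q}(\tilde Y')\equiv(K_{\tilde Y}+tM)+(t-1)S_0+(a-t)S_\infty.$$
The first two terms are pseudo-effective. The last is big, since $\phi$ is
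generically finite on $Y'$. \qed
\medskip

Let $d=[K:\BQ]$, and fix an adelic metric on $M$ defining the height. Suppose
that $x\in X(K)$ has $H_M(x)\leq T$. By Minkowski's theorem, the line
$M_x^{-1}$ contains a vector $v_x\neq0$ of norm at most $1$ at the finite
places and $O(T^{1/d})$ at the infinite places. After multiplying $v_x$ by a
fixed positive integer, the coordinates of $\phi(v_x)$ are integers of $K$ with
all conjugates $O(T^{q/d})$. They therefore lie in a set $A$, independent of
$x$, with $|hA|=O_h(T^q)$.

Apply theorem \ref{main} to $V\to B$ with exponent $a/q$. If $x$ is one of the
points counted in part (1), then $v_x\notin E$ by lemma \ref{cone}. So there
are $O(|hA|^{a/q})=O(T^a)$ such points, uniformly in $b$.

In part (2), lemma \ref{cone} and theorem \ref{open} show that $E$ is not dense
in $V$. So there are an integer $r$ and a dense open $U\subset X$ such that $E$
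meets each fiber of $V\to X$ over $U$ in at most $r$ points. For $x\in U(K)$,
one of $v_x,2v_x,\ldots,(r+1)v_x$ lies outside $E$, and the same count applies.
\qed

\begin{cor} Assume the weak Lang conjecture. Let $K$ be a number field and let
$\epsilon>0$.
\begin{enumerate}
\item Let $X$ be a smooth Fano variety over $K$ and $M$ any ample line bundle.
Some dense open subset of $X$ has $O(T^{\alpha(X,M)+\epsilon})$ rational points
with $H_M\leq T$.
\item A smooth surface of degree $D\geq3$ in $\BP^3_K$ has
$O_{K,D,\epsilon}(T^{1+\epsilon})$ rational points of height at most $T$ off
its lines.
\end{enumerate}
\end{cor}

{\bf Proof.} Since $\alpha(X,-K_X)=1$, theorem \ref{height}(2) gives (1) for
$M=-K_X$. For general $M$ and rational $t>\alpha(X,M)$, a multiple of $K_X+tM$
is effective. Hence $H_{-K_X}\ll H_M^t$ on a dense open set, and (1) follows.

In (2) the surface has Fujita invariant $4-D\leq1$, and a curve of degree
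$e\geq2$ has invariant at most $2/e\leq1$. Apply theorem \ref{height}(1) to the
universal surface of degree $D$. \qed
\medskip

Theorem \ref{main} covers every $a\geq0$, but theorem \ref{height} requires
$a>1$, because the fibers of $V\to X$ are $(1/q)$-exceptional. We do not know
whether the weak Lang conjecture alone gives theorem \ref{height} for
$0<a\leq1$. That range includes the bound $O(T^\epsilon)$ for rational points
on an open subset of a K3 surface.

\begin{thebibliography}{HHHHH}

\bibitem[Ab1]{abr} D. Abramovich: {\em Lang's conjectures, Conjecture H, and
uniformity}, arXiv:alg-geom/9505020 (1995).

\bibitem[Ab2]{fib} D. Abramovich: {\em A high fibered power of a family of
varieties of general type dominates a variety of general type}, Invent. Math.
128 (1997), 481--494.

\bibitem[AV]{av} D. Abramovich, J. F. Voloch: {\em Lang's conjectures, fibered
powers, and uniformity}, New York J. Math. 2 (1996), 20--34.

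\bibitem[BM]{bm} V. Batyrev, Yu. Manin: {\em Sur le nombre des points
rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286
(1990), 27--43.

\bibitem[BGP]{bgp} E. Bombieri, A. Granville, J. Pintz: {\em Squares in
arithmetic progressions}, Duke Math. J. 66 (1992), 369--385.

\bibitem[BZ]{bz} E. Bombieri, U. Zannier: {\em A note on squares in arithmetic
progressions, II}, Rend. Lincei Mat. Appl. 13 (2002), 69--75.

\bibitem[CHM]{chm} L. Caporaso, J. Harris, B. Mazur: {\em Uniformity of
rational points}, J. Amer. Math. Soc. 10 (1997), 1--35.

\bibitem[CG]{cg} J. Cilleruelo, A. Granville: {\em Lattice points on circles,
squares in arithmetic progressions and sumsets of squares}, in Additive
Combinatorics, CRM Proc. Lecture Notes 43 (2007), 241--262.

\bibitem[HMX]{hmx} C. Hacon, J. McKernan, C. Xu: {\em On the birational
automorphisms of varieties of general type}, Ann. of Math. 177 (2013),
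1077--1111.

\bibitem[Has]{has} B. Hassett: {\em Correlation for surfaces of general type},
Duke Math. J. 85 (1996), 95--107.

\bibitem[HB]{hb} D. R. Heath-Brown: {\em The density of rational points on
curves and surfaces}, Ann. of Math. 155 (2002).

\bibitem[McK]{mck} D. McKinnon: {\em Vojta's conjecture implies the
Batyrev--Manin conjecture for K3 surfaces}, Bull. London Math. Soc. 43 (2011);
arXiv:1011.5825.

\bibitem[OAI]{oai} OpenAI: {\em Vojta's conjecture and strong Bombieri--Lang},
preprint, 11 December 2026.

\bibitem[Pac]{pac} P. Pacelli: {\em Uniform boundedness for rational points},
Duke Math. J. 88 (1997), 77--102.

\bibitem[Rud]{rud} W. Rudin: {\em Trigonometric series with gaps}, J. Math.
Mech. 9 (1960), 203--227.

\bibitem[Sal]{sal} P. Salberger: {\em Counting rational points on projective
varieties}, Proc. London Math. Soc. 126 (2023), 1092--1133.

\bibitem[SS]{ss} I. Shkredov, J. Solymosi: {\em The uniformity conjecture in
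additive combinatorics}, SIAM J. Discrete Math. 35 (2021), 307--321.

\bibitem[Vie]{vie} E. Viehweg: {\em Die Additivit\"at der Kodaira Dimension
f\"ur projektive Faserr\"aume \"uber Variet\"aten des allgemeinen Typs},
J. reine angew. Math. 330 (1982), 132--142.

\end{thebibliography}
\end{document}
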